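\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Uu}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Precontact structures and Dirac-Jacobi bundles]{The $h$-principle for precontact structures and regular Dirac-Jacobi bundles}
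\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Thurston's existence theorem for precontact distributions of constant class $2n+1\geq 3$ whose null distribution has any positive rank: on every manifold, closed or not, the only obstruction is Haefliger's. The theorem is relative and holds along the leaves of an arbitrary foliation. It therefore reduces to a formal problem the existence of regular Dirac-Jacobi bundles with such precontact leaves and a prescribed characteristic foliation. When the null distribution has rank two, the obstruction vanishes and the full parametric $h$-principle holds. The same proof gives a parametric version of Thurston's theorem itself. In particular, in dimension at least four, smooth families of $2$-dimensional foliations satisfy the $h$-principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

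A hyperplane distribution $C$ has \emph{constant class} $q=2n+1$ if its curvature has rank $2n$ at every point. For a local defining form $\alpha$, this means that
\[
\alpha\wedge(d\alpha)^n\neq0,\qquad \alpha\wedge(d\alpha)^{n+1}=0 .
\]
We call $C$ a \emph{precontact structure}. The kernel of the curvature is the \emph{null distribution}, and its rank $k$ is the \emph{corank} of $C$. The null distribution is integrable, and a precontact structure is the same as a transversely contact foliation with $k$-dimensional leaves. Darboux's theorem says that there are no local invariants besides $n$ and $k$. The basic global question is which manifolds carry such a structure.

The \emph{Dirac-Jacobi bundles} of Vitagliano \cite{V} put precontact and Jacobi geometry in one framework. They are singular foliations with a precontact form, or a locally conformal presymplectic structure, on each leaf. The Jacobi reduction and the coisotropic embedding theorem of \cite{V} apply when the null distribution is regular. However, constant rank is a differential equation, not a generic condition, and it is not clear that it has many solutions on a closed manifold.

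On open manifolds, existence of transversely contact foliations is governed by the theory of Haefliger \cite{H}. For regular Poisson and Jacobi structures on open manifolds see \cite{FF,DM}. On closed manifolds the answer is known in three boundary cases. The case $n=0$ is Thurston's theorem on codimension one foliations \cite{T2}. The case $k=0$ is the theorem of Borman, Eliashberg and Murphy on contact structures \cite{BEM}. The case $k=1$, where the condition is open and ample, is due to McDuff \cite{M}. For $n\geq1$ and $k\geq2$ we know of no general existence theorem. The closest results are Nariman's Mather--Thurston theorem for contactomorphisms \cite{N}, which produces flat contact bundles up to cobordism, and the constructions of singular foliations with transverse geometry in \cite{LM,FPT}. Nariman also mentions work in progress on adapting Meigniez's proof \cite{Me} of the Mather--Thurston theorem to the contact case.

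In this paper we treat all $n\geq1$ and $k\geq 1$. The normal bundle of the null foliation always carries a Haefliger structure with contact transition maps, and we show that this is the only obstruction to integrability. Our results are the following.
\begin{enumerate}
\item \emph{A contact Haefliger structure, together with an epimorphism of the tangent bundle onto its normal bundle, is concordant to a precontact structure.} This holds on every manifold, relative to any closed set, and along the leaves of any foliation $\Ff$ (Theorem \ref{theor:main}). In the last form it is an existence theorem for Dirac-Jacobi bundles with characteristic foliation $\Ff$.
\item \emph{In corank two no Haefliger structure is needed, and the relative parametric $h$-principle holds} (Theorem \ref{theor:two}).
\item \emph{Both statements hold for ordinary foliations of codimension at least two} (Theorem \ref{theor:fol}). Without parameters this is Thurston's theorem \cite{T1}. With parameters it shows that, in dimension at least four, $2$-dimensional foliations and $2$-plane fields have the same homotopy groups, defined by smooth families. In dimension three, Eynard-Bontemps \cite{E} proved that they have the same connected components.
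\end{enumerate}
For instance, a parallelizable manifold carries hyperplane distributions of every constant class $q\geq3$ allowed by its dimension. The Dirac analogue of (1), for closed $2$-forms of constant rank, is false (Remark \ref{rem:Dirac}). We do not treat locally conformal presymplectic leaves.

Several ideas come from foliation theory. We use wrinkles to produce foliations, as Eliashberg and Mishachev do \cite{EM3}. We fill holes by Reeb components and products of commutators, as Thurston does \cite{T1}, and we use plugs in the manner of Wilson \cite{W}. Three things are added. First, the rotational symmetry of a wrinkle reduces every corank to coranks $0$, $1$ and $2$. Second, there are contact Reeb components, which live on a closed transversal that can be created inside any ball. Third, contactomorphisms near the identity are products of commutators which depend smoothly on them.

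The rest of the paper goes as follows. Section \ref{sec:reminder} recalls precontact structures and the three $h$-principles that we use. Section \ref{sec:Haef} introduces the formal data and reduces their singularities to wrinkles. In Section \ref{sec:fill} we construct Reeb components and fill holes in corank two. In Section \ref{sec:conc} we use the fillings to turn paths of corank one structures into corank two structures. This is what is needed to remove wrinkles in Section \ref{sec:wrinkle}. The main theorems are proved in Section \ref{sec:main}, and ordinary foliations are discussed in Section \ref{sec:fol}. Appendix \ref{app} contains the result on commutators.

\subsection*{Notation, conventions and terminology}
Everything is $C^\infty$. In particular, families are smooth in the parameters, and homotopy groups of spaces of structures are defined by smooth families. Paths are constant near their endpoints. \emph{Near $A$} means on an open neighborhood of $A$, and a deformation is \emph{relative to $A$} if it is constant near $A$.

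Except in Section \ref{sec:fol}, we fix $q=2n+1\geq3$, and $\R^q$ has its standard contact structure. We denote by $\Ff$ a regular foliation of a manifold $M$, of codimension $c$ and with leaves of dimension $q+k$. The case $T\Ff=TM$ is allowed. A family of objects on $N$ parametrized by $t\in P$ is regarded as one object along the fibers of $P\times N\to P$. Differentials are always taken along the leaves. A map preserving the fibers is called \emph{fibered}.

\section{Reminder on precontact structures and wrinkles}\label{sec:reminder}

\begin{definition}
An \emph{almost precontact structure} along $\Ff$ is a hyperplane subbundle $C\subset T\Ff$ with a form $\omega:\wedge^2C\to T\Ff/C$ of constant rank $2n$. The kernel $K$ of $\omega$ is its \emph{null distribution}. The structure is \emph{genuine}, or a \emph{precontact structure}, if $\omega$ is the curvature of $C$. For $k=1$ we also say \emph{even-contact}.
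\end{definition}

A \emph{contact vector bundle} is a rank $q$ vector bundle $\nu$ with a hyperplane subbundle $\nu_0$ and a non-degenerate form $\wedge^2\nu_0\to\nu/\nu_0$. The \emph{normal bundle} $T\Ff/K$ of an almost precontact structure is a contact vector bundle. Conversely, an epimorphism of $T\Ff$ onto a contact vector bundle determines an almost precontact structure. Almost and genuine structures pull back along fibered maps transverse to $K$. If $V$ is a contact $q$-manifold, the \emph{trivial structure} on $V\times S$ is the one pulled back from $V$. By Darboux's theorem, every precontact structure is locally trivial, smoothly in the leaf.

\begin{remark}\label{rem:DJ}
Let $C$ be a precontact structure along $\Ff$ and let $\theta:T\Ff\to L:=T\Ff/C$ be the projection. Let $DL$ be the Atiyah algebroid of $L$, with symbol $\sigma$, and put $\mathcal I=\sigma^{-1}(T\Ff)$. Then
\[
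\mathfrak L=\{(\Delta,\psi)\in DL\oplus J^1L:\ \Delta\in\mathcal I,\ \psi|_{\mathcal I}=-i_\Delta d_D(\theta\circ\sigma)\}
\]
is a Dirac-Jacobi structure with characteristic foliation $\Ff$ and null distribution $K$. By \cite[Sections 5 and 7]{V}, we obtain in this way exactly those Dirac-Jacobi bundles with characteristic foliation $\Ff$ whose leaves carry nowhere zero precontact forms and whose null distribution has constant rank $k$. We call them \emph{regular of class $q$}.
\end{remark}

We now state the three results on which we build.

\begin{theorem}[McDuff \cite{M}]\label{theor:McD}
Let $k=1$. A cooriented almost even-contact structure along $\Ff$ which is genuine near a closed set $A$ is homotopic, relative to $A$, to a genuine one.
\end{theorem}

This is an instance of convex integration \cite{EMb}, and the foliation causes no change. Indeed, along a principal subspace the leafwise form $\alpha\wedge(d\alpha)^n$ varies by $n\,\alpha\wedge(d\alpha)^{n-1}\wedge\tau\wedge\eta$, with $\tau$ fixed and $\eta$ arbitrary. A $2n$-form in dimension $2n+2$ is a bivector, so this linear function of $\eta$ has even rank, and the relation is ample. Applied on $M\times\R$, the theorem gives the corresponding statement for paths.

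\begin{theorem}[Borman, Eliashberg, and Murphy {\cite[Theorems 1.1, 1.2 and Section 3]{BEM}}]\label{theor:BEM}
Let $T$ be a closed disc and $N$ a closed $q$-ball. Consider a family of almost contact structures on the fibers of $T\times N$ which is genuine near $\partial(T\times N)$, and which is genuine near a family of overtwisted discs, one in each fiber. Then it is homotopic, relative to $\partial(T\times N)$, to a family of contact structures. Moreover, $\R^q$ has an overtwisted contact structure $\xi_{\mathrm{ot}}$ which is joined to the standard one by a compactly supported homotopy of almost contact structures.
\end{theorem}

Take coordinates $t\in\R^c$, $v=(y,z)\in\R^{q-1}\times\R$ and $x=(x',x'')\in\R^{j}\times\R^{k-j}$, with $0\leq j\leq k$. The \emph{standard fibered wrinkle} is the map
\begin{equation}\label{eq:w}
w(t,v,x)=\bigl(y,\ z^3+3(|t|^2+|y|^2-1)z+Q(x)\bigr),\qquad Q(x)=|x'|^2-|x''|^2,
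\end{equation}
considered on a neighborhood $W$ of the \emph{membrane} $\{x=0,\ |t|^2+|v|^2\leq1\}$. A \emph{regularized differential} of $w$ is an epimorphism
\begin{equation}\label{eq:reg}
dw+\rho\,dz\otimes\partial_z,
\end{equation}
where $\rho$ has compact support in $W$ and $\rho+3(|t|^2+|v|^2-1)>0$ on $\{x=0\}$. These functions $\rho$ form a convex set, and they can be supported arbitrarily close to the membrane.

\begin{theorem}[Eliashberg and Mishachev {\cite[Section 1.5]{EM1}}]\label{theor:EM}
Let $P,N$ be closed manifolds, with $\dim N=q+k$. Let $f:P\times N\to\R^q$ be a map, and let $\varphi$ be a family of epimorphisms $TN\to\R^q$ with $\varphi=df$ near a closed set $A\subset P\times N$. Then there is a map $f'$, arbitrarily $C^0$-close to $f$ and equal to $f$ near $A$, with the following properties. It is a submersion on the fibers outside finitely many disjoint, arbitrarily small open sets. On each of them it has the form \eqref{eq:w}, after fibered changes of coordinates in the source and in the target. Its regularized differential is homotopic to $\varphi$ relative to $A$.
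\end{theorem}

Notice that the membranes of $f'$ do not meet $A$.

\section{Contact Haefliger structures along a foliation}\label{sec:Haef}

Let $\Gamma$ be the \'etale groupoid of germs of diffeomorphisms of $\R^c\times\R^q$ of the form $(t,v)\mapsto(g(t),g_t(v))$, where each $g_t$ is a contactomorphism.

\begin{definition}
A \emph{contact Haefliger structure} $\Hh$ along $\Ff$ is given, up to the usual equivalence of cocycles, by an open cover $\{U_i\}$ of $M$, submersions $t_i:U_i\to\R^c$ defining $\Ff$, arbitrary smooth maps $f_i:U_i\to\R^q$, and continuous maps $\gamma_{ij}:U_i\cap U_j\to\Gamma$, such that $\gamma_{ij}\gamma_{jl}=\gamma_{il}$ and $\gamma_{ii}$ is the unit at $(t_i,f_i)$.
\end{definition}

The bundles $f_i^*T\R^q$ glue to a contact vector bundle $\nu\Hh$, and the $df_i$ glue to a morphism $d\Hh:T\Ff\to\nu\Hh$. Precontact structures along $\Ff$ are the same as Haefliger structures for which $d\Hh$ is onto. Haefliger structures pull back along all fibered maps.

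\begin{definition}
A \emph{formal structure} along $\Ff$ is a pair $(\Hh,\varphi)$, where $\Hh$ is a contact Haefliger structure and $\varphi:T\Ff\to\nu\Hh$ is an epimorphism. It is \emph{holonomic} where $\varphi=d\Hh$. A \emph{concordance} of Haefliger structures is a Haefliger structure along the foliation $\Ff\times[0,1]$ of $M\times[0,1]$, pulled back from $M$ near both ends. A concordance of formal structures has, in addition, an epimorphism of the pull-back of $T\Ff$ onto its normal bundle. It is \emph{constant} over an open set $U$ if over $U\times[0,1]$ it is pulled back from $U$.
\end{definition}

A formal structure has an underlying almost precontact structure, and a concordance has an underlying homotopy.

\begin{remark}\label{rem:HEP}
Suppose that a structure is given on $M$, and that a concordance starting from it is given near a closed set. Pulling back along $(p,\tau)\mapsto(p,\chi(p)\tau)$, for a cut-off function $\chi$, extends the concordance to $M$. In particular, whether a germ along a closed set extends to $M$ depends only on its concordance class.
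\end{remark}

The next lemma lets us forget about Haefliger structures whenever a construction is pulled back from a half-space. Its compact sets may meet the boundary $r=0$.

\begin{lemma}\label{lem:half}
Let $Y=P\times N\times[0,r_0)$, fibered over $P$. Consider two formal structures on $Y$ which agree outside a compact set, and a compactly supported homotopy $\fa_\tau$ between the underlying almost precontact structures. Then there is a compactly supported concordance between them with underlying homotopy $\fa_\tau$.
\end{lemma}

\begin{proof}
The normal bundles of the $\fa_\tau$ form a contact vector bundle $\nu$ on $Y\times[0,1]$. The data give a Haefliger structure $\Hh$ with normal bundle $\nu$ on the complement of a compact set $\Omega'=\Omega\times[0,r_1]\times[\delta,1-\delta]$. Let $\pi$ be a self-map of $Y\times[0,1]$ which only changes $r$, never decreases it, is the identity outside a compact subset of $Y\times(0,1)$, and sends $\Omega'$ into $\{r>r_1\}$. The image of $\pi$ misses $\Omega'$, so $\pi^*\Hh$ is defined everywhere. Parallel transport in the $r$-direction gives an isomorphism of contact vector bundles $\pi^*\nu\simeq\nu$, which is the identity where $\pi$ is. The projections onto $\nu$ then make $\pi^*\Hh$ the required concordance.
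\end{proof}

A \emph{wrinkle} of a formal structure is a foliated chart $W$ in which $\varphi$ is given by \eqref{eq:reg} and $\Hh=w^*\zeta$. Here $\zeta$ is an arbitrary family of contact structures defined near the image of $w$.

\begin{proposition}\label{prop:wrinkled}
A formal structure which is holonomic near a closed set $A$ is concordant, relative to $A$, to one which is holonomic outside a locally finite family of disjoint wrinkles contained in $M\smallsetminus A$.
\end{proposition}

\begin{proof}
We use the graph of $\Hh$ \cite{H}. Neighborhoods of the graphs of the $f_i$ in $U_i\times\R^q$ glue, by means of the $\gamma_{ij}$, to a manifold with a submersion onto $M$. It carries a Haefliger structure, and $\Hh$ is the pull-back of the latter along a section $e$. A homotopy of $e$, covered by epimorphisms, gives a concordance. All our homotopies of $e$ will be $C^0$-small, so that $e$ is always given by a map to $\R^q$ in each chart.

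Choose a locally finite family of closed cubes $B_j^+$ in foliated charts, each lying in some $U_i$, and cubes $B_j\subset\Int B_j^+$ which cover $M$. We construct closed sets $A=A_0\subset A_1\subset\cdots$ with $B_j\subset A_j$. After the $j$-th step, $A_j$ contains a finite disjoint union $N_j$ of compact neighborhoods of membranes, whose interiors are wrinkles, and the structure is holonomic near $A_j'=A_j\smallsetminus\Int N_j$.

On $B_j^+$, the pair $(e,\varphi)$ consists of a map to $\R^q$ and a map to the space of epimorphisms $\R^{q+k}\to\R^q$. Embed the cube in a product of tori, extend both maps, and apply Theorem \ref{theor:EM} relative to $A'_{j-1}\cap B_j^+$. Let $B'$ be the union of $B_j\smallsetminus\Int N_{j-1}$ and of the new membranes which meet this set. These membranes are small, connected and disjoint from $A_{j-1}'$. Hence they lie in $\Int B_j^+\smallsetminus A_{j-1}$. Take the regularizations so close to their membranes that the other ones miss $B'$. As $B'\cap A_{j-1}\subset A'_{j-1}$, we get a homotopy of $(e,\varphi)$ near $A_{j-1}\cup B'$ which is constant near $A_{j-1}$. Extend it by a cut-off function supported in $B_j^+$. Add small compact neighborhoods of the retained membranes to $N_{j-1}$ to form $N_j$, shrink the regularizations into them, and put $A_j=A_{j-1}\cup B'\cup N_j$. By local finiteness, the successive homotopies can be concatenated.
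\end{proof}

\section{Reeb components and fillings}\label{sec:fill}

Let $(V,\ker\alpha)$ be a contact $q$-manifold. A $1$-form $\Aa$ on a manifold $S$, with values in $C^\infty_c(V)$, is a connection on $V\times S\to S$ whose parallel transport is by contactomorphisms. If it is flat, then $\ker(\alpha-\Aa)$ is a precontact structure of class $q$, whose null distribution is the horizontal one. In particular, a compactly supported function $H$ on $V\times\R$ defines an even-contact structure
\[
C_H=\ker(\alpha-H\,ds).
\]
Let $\HH=\R\times(-\infty,0]$, with coordinates $(s,\mu)$.

\begin{definition}
A \emph{filling} of $H$ is a precontact structure of class $q$ on $V\times\HH$ which is trivial outside a compact set and is the pull-back of $C_H$ near $V\times\partial\HH$. A compact set $\Omega\subset V\times\R$ is \emph{fillable} if there are
\begin{enumerate}
\item a convex $C^\infty$-neighborhood $\Uu$ of $0$ among functions supported in $\Omega$,
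\item fillings $E_H$ of all $H\in\Uu$, depending smoothly on $H$, and
\item a path of fillings of $0$ from $E_0$ to the trivial structure,
\end{enumerate}
with one compact set and one collar of the boundary serving for all these fillings.
\end{definition}

We want to fill small sets in $\R^q\times\R$. We first do it for the closed contact manifold
\begin{equation}\label{eq:V}
V=\{(z_0,z')\in\CC\times\CC^n:(\log|z_0|)^2+|z'|^2=1\}\simeq S^1\times S^{2n}.
\end{equation}
Write $\log z_0=h+i\theta$ and $z'_j=x_j+iy_j$. The hypersurface $V$ is strictly pseudoconvex, and its complex tangencies are the kernel of the contact form
\[
\alpha=h\,d\theta+\beta,\qquad\beta=\textstyle\sum(x_j\,dy_j-y_j\,dx_j).
\]
Both $h$ and $\beta$ live on $S^{2n}$. Let $G$ be the group of coorientation preserving contactomorphisms of $V$, and let $R\in G$ be the rotation $\theta\mapsto\theta+\pi$.

\begin{lemma}[A pair of Reeb components]\label{lem:Reeb}
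Let $D$ be a $2$-disc. There is a path of precontact structures on $V\times D$, trivial near $V\times\partial D$, which starts at the trivial structure and ends at a structure of the following kind. Over the complement of two disjoint open discs $D^\pm\subset D$ it is a flat connection, with holonomy $R^{\pm1}$ around $D^\pm$.
\end{lemma}

\begin{proof}
On each disc $D^\pm$ take a polar radius $r\in[0,5)$. Let $b(r)$ be supported in $(1,5)$ and equal to $1$ on $[2,4]$. Let $a(r)$ vanish near $r=3$, with $1-a$ supported in $(2,4)$. Put $a=1$ and $b=0$ outside $D^\pm$. Let $\eta$ be a closed $1$-form on the complement of the two centers, zero near $\partial D$, with periods $\pm\pi$. Redefine $\eta$ to be zero where $r\leq3$. Consider
\begin{equation}\label{eq:gamma}
h\,\gamma+\beta,\qquad\gamma=\bigl(1-\tau_2(1-a)\bigr)(d\theta+\tau_3\eta)+\tau_1b\,dr,
\end{equation}
and let $\tau_1,\tau_2,\tau_3$ go from $0$ to $1$ one after the other. These forms are smooth, because $a\eta$ is smooth.

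Outside the support of $\tau_2(1-a)$, the form $\gamma$ is closed and $\gamma(\partial_\theta)=1$. So locally $\gamma=d\Theta$, and $h\gamma+\beta$ is the pull-back of $\alpha$ along a submersion. Where $\tau_2>0$ and $2<r<4$, we have locally
\[
h\gamma+\beta=(h\,dr+\beta)+\bigl(1-\tau_2(1-a(r))\bigr)h\,d\Theta,\qquad \partial_\theta\Theta=1.
\]
This is pulled back along a submersion from the $(q+1)$-manifold $S^{2n}\times\R^2$, with coordinates $(r,\Theta)$ on the second factor. There it is even-contact, because $h\,dr+\beta$ is a contact form on each hypersurface $\Theta=\mathrm{const}$. So the class is always $q$. At the end, outside $D^\pm$, the form is $\alpha+h\eta$, and $h$ is the Hamiltonian of $\partial_\theta$. This gives the stated holonomies.
\end{proof}

\begin{proposition}\label{prop:fillV}
For $V$ as in \eqref{eq:V}, the set $V\times[0,1]$ is fillable.
\end{proposition}

\begin{proof}
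By Proposition \ref{prop:comm} there are conjugates $R_j=\psi_jR\psi_j^{-1}$, $j=0,\dots,m$, and smooth maps $f_j$ from a neighborhood of $\id\in G$ to $G$, such that
\[
f_j(\id)=\id,\qquad g=\prod_j f_j(g)R_jf_j(g)^{-1}R_j^{-1}.
\]
Choose disjoint discs $D_j\subset\Int\HH$. On $V\times D_j$ put the image under $\psi_j\times\id$ of the structure of Lemma \ref{lem:Reeb}, and elsewhere put the trivial structure. This is $E_0$. The lemma provides the path to the trivial structure.

Take a large closed half-disc in $\HH$ containing the $D_j$ and $[0,1]\times\{0\}$, and remove from it all the $D_j^\pm$. Over the resulting surface $S$, the structure $E_0$ is a flat connection $\Aa_0$. Join the circles $\partial D_j^\pm$ to the round part of the outer boundary by disjoint arcs. Choose them so that the two arcs with index $j$ are consecutive and miss the other discs $D_i$. Let $\Lambda$ be the union of $\partial S$ and the arcs. Then $S\smallsetminus\Lambda$ is an open disc. With the arcs suitably ordered, the holonomy of $\Aa_0$ along its boundary reads $\prod R_jR_j^{-1}$.

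Define a flat connection $\Aa_H$ near $\Lambda$ by changing $\Aa_0$ in two ways. Near $\partial\HH$ replace it by $H\,ds$, and call $g^{-1}$ the holonomy of this piece. Next, choose a segment of the arc leading to $D_j^+$ which lies outside $D_j$. Near it, insert a connection pulled back from the segment, with holonomy $f_j(g)$. To do so, use the straight path from $\id$ to $f_j(g)$ in a fixed chart of $G$. The boundary of the disc runs along each arc twice, so its holonomy becomes
\[
g^{-1}\prod_jf_j(g)R_jf_j(g)^{-1}R_j^{-1}=\id .
\]
Hence, on a closed annulus in $S\smallsetminus\Lambda$ close to $\Lambda$, the connection $\Aa_H$ is the gauge transform of $\Aa_0$ by a map into $G$. Normalize this map to be $\id$ at one point. It then depends smoothly on $H$, and is constant for $H=0$. For small $H$ it takes values in the chart, and we can cut it off to $\id$ near the inner edge of the annulus. This extends $\Aa_H$ to a flat connection on $S$, equal to $\Aa_0$ near each $\partial D_j^\pm$. Together with $E_0$ over the $D_j^\pm$, it defines $E_H$.
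\end{proof}

To pass from $V$ to $\R^q$, we create a closed transversal.

\begin{lemma}\label{lem:plug}
There is a compactly supported path of even-contact structures on $\R^q\times\R$, from the trivial structure $C_{\mathrm{tr}}$ to a structure $C'$, such that
\begin{enumerate}
\item $C'$ has a closed transversal, contactomorphic to $V$, which meets the ray $\{0\}\times[0,\infty)$ exactly at the origin, and
\item $C'=C_{\mathrm{tr}}$ near this ray.
\end{enumerate}
\end{lemma}

\begin{proof}
A nowhere zero vector field $X$ on a subset of $\CC^{n+1}$ defines an almost even-contact structure $\fa(X)$, with null line $\R X$: take the hyperplane $(iX)^\perp$ with the restriction of the K\"ahler form. Let $p$ be the unique maximum point of $\operatorname{Re}z_0$ on $V$. Identify $\CC^{n+1}$ affinely with $\R^q\times\R$, so that $p$ is the origin, the last coordinate $r$ is $\operatorname{Re}z_0$ up to a constant, $\partial_r$ is the outer normal of $V$ at $p$, and $C_{\mathrm{tr}}=\fa(\partial_r)$ at $p$. Then $C_{\mathrm{tr}}$ is homotopic to $\fa(\partial_r)$.

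Near $p$, the structure $C_{\mathrm{tr}}$ induces a contact germ on $V$ with the same orientation as $\ker\alpha$. By Darboux's theorem and the disc theorem, $\ker\alpha$ is isotopic to a contact structure having this germ at $p$. Choose a line field transverse to $V$ and spanned by $\partial_r$ near $p$. Projection along it defines an even-contact germ $C'$ along $V$, which equals $C_{\mathrm{tr}}$ near $p$.

Both $d\alpha$ and the K\"ahler form are positive on the complex lines of $\ker\alpha$. So, along $V$, the germ $C'$ is homotopic to $\fa(X)$, where $X$ is the outer normal. The field $X$ is orthogonal to $\partial_\theta$, hence homotopic to it. The direction of $\partial_\theta$ is a map $V\to S^q$ which factors through a circle, and it is null-homotopic because $q\geq2$. Therefore $C'$ and $C_{\mathrm{tr}}$ are homotopic along $V$.

Trivialize the bundle of almost structures so that $C_{\mathrm{tr}}$ is constant. A null-homotopic map is null-homotopic as a based map, so the homotopy can be taken constant near $p$. It then extends to a compactly supported homotopy of $C_{\mathrm{tr}}$, constant near the ray, whose end is equal to $C'$ near $V$. Apply Theorem \ref{theor:McD} to this end, relative to $V$, the ray and the complement of a large ball. Then apply it to the path.
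\end{proof}

\begin{proposition}\label{prop:fill}
There is a closed ball $B\subset\R^q$ around $0$ such that $B\times[0,1]$ is fillable.
\end{proposition}

\begin{proof}
Let the path of Lemma \ref{lem:plug} be supported in $\R^q\times(r_0,r_1)$. The null lines close to the ray identify a small ball $B'\subset\R^q$ around $0$ with a contact ball in $V$. Flowing along null lines, we get an embedding
\[
\Pi:=(V\times[-1,0])\cup(B'\times[0,1])\longrightarrow\R^q\times(r_0,r_1]
\]
which pulls $C'$ back to the trivial structure and sends $(v,1)$ to $(v,r_1)$. Take $B\subset\Int B'$. A Hamiltonian $H$ supported in $B\times[0,1]$ can be regarded as a Hamiltonian on $V\times\R$, after multiplication by the ratio of the two contact forms. Rescaling $\mu$, we may assume that the fillings of Proposition \ref{prop:fillV} are supported in $V\times I\times(-1,0]$, for a bounded open interval $I$.

Embed the annulus $S^1\times[r_0,r_1]$ in $\HH$ so that an arc of $S^1\times\{r_1\}$ is the interval $I\subset\partial\HH$, and the radii ending on this arc are vertical. Put the pull-back of $C'$ over the annulus and the trivial structure elsewhere. This is a filling of $0$, and Lemma \ref{lem:plug} joins it to the trivial one. It contains $\Pi\times I$ with the trivial structure. Replace the latter by the filling of $H$ on $V\times[-1,0]\times I$, and by the pull-back of $C_H$ on $B'\times[0,1]\times I$. The result is a filling of $H$ on $\R^q\times\HH$, depending smoothly on $H$. For $H=0$ we deform it to the trivial structure by undoing first the Reeb components and then $C'$.
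\end{proof}

\section{Concordances of even-contact structures}\label{sec:conc}

The \emph{suspension} of a path $\fa_\lambda$ of almost precontact structures along $\Ff$ is the almost precontact structure along $\Ff\times[0,1]$ which restricts to $\fa_\lambda$ on $M\times\{\lambda\}$ and has $\partial_\lambda$ in its null distribution.

\begin{proposition}\label{prop:conc}
Let $k=1$, and let $\fa_\lambda$ be a compactly supported path of cooriented almost even-contact structures along $\Ff$ with genuine endpoints. Then its suspension is homotopic to a precontact structure, by a homotopy compactly supported in $M\times(0,1)$.
\end{proposition}

\begin{proof}
Call a path \emph{good} if the conclusion holds for it. This property is preserved by concatenation and by compactly supported homotopies with fixed endpoints. We first describe two kinds of good paths.

\emph{Isotopies.} Let $C$ be genuine, and let $\Psi_\lambda$ be a compactly supported isotopy along the leaves. The pull-back of $C$ along $(p,\lambda)\mapsto\Psi_\lambda(p)$ is genuine. Scaling the $\lambda$-derivative of this map to zero deforms it to the suspension of $\Psi_\lambda^*C$. So this path is good.

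\emph{Small Hamiltonians.} Take $B$, $\Uu$ and $E_H$ from Proposition \ref{prop:fill}. Let $\mathbb B\subset\R^q\times\R$ be the product of a closed ball and a closed interval, so large that its interior contains $B\times[0,1]$ and the projection of the supports of all the fillings. A \emph{box} for an even-contact structure is a foliated chart $P\times\mathbb B\to M$, with $P$ a closed $c$-disc, in which the structure is trivial. Its \emph{core} is the interior of $P\times B\times[0,1]$. By Darboux's theorem and rescaling, every point lies in the core of a box.

Let $H$ be compactly supported in a core, with $H_t=H(t,-)\in\Uu$ for all $t\in P$. We claim that the linear path from the trivial structure to $C_H$ is good. For $t$ near the projection of $\supp H$, take the filling $E_{H_t}$. Further out it equals $E_0$, and we use the path from $E_0$ to the trivial structure, with a cut-off function of $t$, to make the family trivial near $\partial P$. After an affine change of $\mu$, we have a genuine structure on $P\times\mathbb B\times[0,1]$ which agrees with the suspension near the boundary. Now replace $H$ by $\kappa H$, $\kappa\in[0,1]$. The two structures vary continuously and keep agreeing near the boundary. For $\kappa=0$ they are homotopic relative to the boundary. By homotopy extension the same is true for $\kappa=1$, as claimed.

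\emph{The general case.} By Theorem \ref{theor:McD} we may assume that $\fa_\lambda=\ker\alpha_\lambda$ is genuine, with $\alpha_\lambda$ independent of $\lambda$ outside a compact set $\Omega$. By compactness, it is enough to show that the piece of the path between $\lambda$ and $\lambda'$ is good whenever both are close to a given $\lambda_0$. Cover $\Omega$ by finitely many cores of boxes for $\ker\alpha_{\lambda_0}$, and take a subordinate partition of unity $\chi_j$ near $\Omega$. The even-contact condition is open. So our piece is homotopic to the broken line with vertices
\[
\beta_j=\alpha_\lambda+(\chi_1+\dots+\chi_j)(\alpha_{\lambda'}-\alpha_\lambda),
\]
all of which are $C^\infty$-close to $\alpha_{\lambda_0}$.

Consider the segment $\beta^\tau$, $\tau\in[0,1]$, from $\beta_{j-1}$ to $\beta_j$. The $j$-th box can be perturbed to a box for $\ker\beta_{j-1}$: apply Gray's argument on the slice $s=0$, then flow along the null lines. The new core still contains $\supp\chi_j$. In the new box, $\ker\beta^\tau$ is a small deformation of the trivial structure, supported in the core. It induces contact structures on the slices where $t$ and $s$ are constant. Gray's argument on these slices gives a small isotopy $\Psi_\tau$, supported in the core and preserving $t$ and $s$, such that $\Psi_\tau^*\ker\beta^\tau$ is standard on every slice. This means that $\Psi_\tau^*\ker\beta^\tau=C_{H^\tau}$, with $H^\tau$ supported in the core and $H^0=0$. If $\lambda,\lambda'$ are close enough to $\lambda_0$, then $H^1_t\in\Uu$ for all $t$. The segment is homotopic to the linear path leading to $C_{H^1}$, followed by the path $(\Psi_\tau)_*C_{H^1}$. Both are good.
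\end{proof}

\section{Elimination of wrinkles}\label{sec:wrinkle}

The map \eqref{eq:w} depends on $x$ only through $u=Q(x)$. So the Haefliger structure of a wrinkle is the pull-back of an even-contact structure, and it is singular only because the null lines are not transverse to $\{u=0\}$. We will make them transverse. When $Q$ is indefinite, the pull-back of this change does not have compact support, and we cut it off by Proposition \ref{prop:conc}.

\begin{proposition}\label{prop:elim}
Let $k\geq1$. A wrinkle $W$ is concordant to a holonomic structure, by a concordance compactly supported in $W$.
\end{proposition}

\begin{proof}
For small $\delta>0$, put
\[
T=\{|t|^2\leq1+\delta\},\qquad Z=\{(t,v):t\in T,\ |t|^2+|v|^2\leq1+2\delta\}.
\]
Thus $Z$ is a trivial bundle of $q$-balls over $T$, with the membrane in its interior. Let $\overline w(t,v,u)$ be obtained from \eqref{eq:w} by writing $u$ for $Q(x)$. It is a fibered submersion. For small $\eps>0$, we get an even-contact structure $C=\overline w^*\zeta$ on the fibers of $Z\times(-3\eps,3\eps)$, and $\Hh$ is its pull-back along $u=Q(x)$. We identify $Z$ with $Z\times\{0\}$. Fix a function $\rho_0$, compactly supported in $\Int Z$, with $\rho_0+3(|t|^2+|v|^2-1)>0$. Outside $\supp\rho_0$, the null lines of $C$ are transverse to $Z$, so $C$ induces contact structures there. We may assume that the function $\rho$ in \eqref{eq:reg} is supported as close to $\supp\rho_0\times\{0\}$ as we like.

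\emph{Step 1: overtwisted discs.} We arrange that the fibers of $Z\smallsetminus\supp\rho_0$ contain a family of overtwisted discs.

Choose a family of Darboux balls in these fibers, with coordinates $v'$, and extend $v'$ for small $|u|$ so that it is constant on null lines. Upstairs, $(t,v',x)$ are then coordinates in which $\Hh$ is trivial, and $v'$ depends on $x$ only through $Q(x)$. The formal structure is holonomic in this chart.

Fix a small $x_0\in\R^k\smallsetminus\{0\}$ and put $r_0=|x_0|^2$. Rescale $\xi_{\mathrm{ot}}$ and its homotopy so that they are supported in the Darboux ball. Suspend, in a variable $r$, the path going from the standard structure to $\xi_{\mathrm{ot}}$ and back. This suspension is homotopic to the trivial structure with compact support. So Theorem \ref{theor:McD} gives a path of even-contact structures, compactly supported in the product of the ball and $(r_0/2,2r_0)$, from the trivial structure to one which is the pull-back of $\xi_{\mathrm{ot}}$ near $r=r_0$. Run this path up to a time depending on $t$. Take the time to be $0$ near $\partial T$, and $1$ on a smaller concentric disc whose interior contains the projection of $\supp\rho_0$.

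Lemma \ref{lem:half}, with $r\in[0,3r_0)$, turns this homotopy into a concordance. Pull it back along $r=|x-x_0|^2$. The epimorphisms pull back to epimorphisms, because $r$ has no critical points where the path is not trivial. At the end the structure is again holonomic in the chart. For $t$ in the smaller disc and $x$ near $0$, it is the pull-back of $\xi_{\mathrm{ot}}$ along $v'$.

Replace $T$ by the smaller disc and decrease $\eps$. Then $\Hh$ is still the pull-back along $u=Q(x)$ of an even-contact structure, which we again call $C$. It is unchanged near $\supp\rho_0\times(-3\eps,3\eps)$, its null lines are transverse to $Z$ outside $\supp\rho_0$, and we have the required discs.

\emph{Step 2: transversality along $Z$.} Let $\chi(u)$ be supported in $(-\eps,\eps)$, with $\chi(0)=1$. For $\lambda\in[0,1]$, let $\varphi_\lambda$ be the epimorphism onto the normal bundle of $C$ which is given by
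\[
d\overline w+\lambda\rho_0\chi\,dz\otimes\partial_z
\]
near the support of $\rho_0\chi$, and by the projection elsewhere. Let $\fa_\lambda$ be the underlying almost structure. Then $\fa_0=C$, and the null lines of $\fa_1$ are transverse to $Z$ everywhere.

Along $Z$, the structure $\fa_1$ amounts to a transverse line field and a family of almost contact structures. Keep the first, and deform the second to a family of contact structures by Theorem \ref{theor:BEM}. Pull these back to a neighborhood of $Z$ along the null lines of $\fa_1$. We get an even-contact germ along $Z$, equal to $C$ near $\partial Z$. Extend the homotopy, and then apply Theorem \ref{theor:McD} relative to $Z$ and to the outside of a compact set. In this way we continue the path $\fa_\lambda$ to $\lambda\in[0,2]$, so that
\begin{itemize}
\item the path is compactly supported in $\Int Z\times(-\eps,\eps)$,
\item for $\lambda\geq1$, the null lines of $\fa_\lambda$ are transverse to $Z$,
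\item $\fa_2$ is genuine.
\end{itemize}

\emph{Step 3: cutting off.} Put $Y=\Int Z\times(-3\eps,3\eps)\times[0,3\eps)$, with coordinates $(t,v,u,r)$, and consider the proper map
\[
\pi:\Int Z\times\{|x|^2<3\eps\}\longrightarrow Y,\qquad\pi(t,v,x)=(t,v,Q(x),|x|^2).
\]
Choose $\lambda(r)\in[0,2]$ equal to $2$ near $[0,\eps]$ and to $0$ near $[2\eps,3\eps)$. For $\kappa\in[\frac12,1]$, let $\mathfrak b_\kappa$ be the suspension of $r\mapsto\fa_{\kappa\lambda(r)}$. By Proposition \ref{prop:conc}, $\mathfrak b_1$ is homotopic to a genuine structure $\widehat C$, by a homotopy compactly supported in
\[
Y'=\{|u|<\eps<r<2\eps\}.
\]
Altogether we have a compactly supported homotopy from $\mathfrak b_{1/2}$ to $\widehat C$.

The map $\pi$ is transverse to all the null distributions of this homotopy. Indeed, over $Y'$ we have $|Q(x)|<|x|^2$, so $x'$ and $x''$ are both non-zero and $\pi$ is a submersion. Outside $Y'$, the vector $\partial_r$ is null, so it is enough to consider the map $(v,x)\mapsto(v,Q(x))$. For $x\neq0$ it is a submersion. For $x=0$, the image of its differential is the tangent space to the fiber of $Z$, and the relevant structure is $\fa_{2\kappa}$ with $2\kappa\geq1$. So transversality follows from Step 2.

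Now, $\mathfrak b_{1/2}$ underlies the formal structure on $Y$ consisting of the pull-back of $C$ and the epimorphisms $\varphi_{\lambda(r)/2}$. Lemma \ref{lem:half} gives a compactly supported concordance from this formal structure to $\widehat C$, with the above underlying homotopy. By transversality, it pulls back along $\pi$ to a compactly supported concordance of formal structures. The latter ends at the precontact structure $\pi^*\widehat C$. It starts at $\Hh$, with the epimorphism \eqref{eq:reg} for
\[
\rho=\tfrac12\lambda(|x|^2)\,\rho_0(t,v)\,\chi(Q(x)).
\]
This is a regularized differential, so it is linearly homotopic to the given one.
\end{proof}

\section{Existence of regular Dirac-Jacobi bundles}\label{sec:main}

\begin{theorem}\label{theor:main}
Let $q\geq3$ be odd, let $k\geq1$, and let $\Ff$ be a foliation with leaves of dimension $q+k$ on any manifold $M$. Every formal structure along $\Ff$ which is holonomic near a closed set $A$ is concordant, relative to $A$, to a precontact structure of class $q$ along $\Ff$.
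\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:wrinkled}, and then Proposition \ref{prop:elim} in each wrinkle.
\end{proof}

In view of Remark \ref{rem:DJ}, we get the following

\begin{corollary}\label{cor:DJ}
Let $k\geq1$. An almost precontact structure along $\Ff$ is homotopic to the one induced by a regular Dirac-Jacobi bundle of class $q$ with characteristic foliation $\Ff$ if and only if its normal bundle is isomorphic, as a contact vector bundle, to that of a contact Haefliger structure along $\Ff$.
\end{corollary}

\begin{corollary}\label{cor:path}
Two precontact structures of positive corank on $M$ which are concordant as formal structures are joined by a path of precontact structures.
\end{corollary}

\begin{proof}
Extend the concordance constantly to $M\times\R$. Taking the last coordinate as $t$, regard it as a formal structure along the slices $M\times\{t\}$. It is holonomic near $\{t\leq0\}\cup\{t\geq1\}$, and Theorem \ref{theor:main} applies.
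\end{proof}

\begin{example}
A map from $M$ to a contact $q$-manifold defines a Haefliger structure along any foliation. Take a constant map. We see that every foliation of dimension greater than $q$ with $q$ independent tangent vector fields is the characteristic foliation of a regular Dirac-Jacobi bundle of class $q$. In particular, a parallelizable $m$-manifold has precontact structures of every odd class $3\leq q<m$. The case $q=m$ is in \cite{BEM}.

For $2q\leq m$, a field of $q$-planes on $S^m$ exists only if a field of $q$-frames does \cite[Section 27]{S}. So in this range $S^m$ has a precontact structure of class $q$ if and only if $q$ is smaller than the Radon--Hurwitz number of $m+1$ \cite{A}.
\end{example}

\begin{remark}
The condition in Corollary \ref{cor:DJ} cannot be dropped in large corank. For $T\Ff=TM$, it forces the real Pontryagin ring of the normal bundle to vanish in degrees above $2q$ \cite{B}. This fails for $\R\oplus\mathcal O(1)^{\oplus n}$ on $\CC P^{q+1}$, which is a quotient of the tangent bundle after we multiply by a torus of large dimension.
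\end{remark}

In corank two, however, the condition always holds.

\begin{proposition}\label{prop:two}
Let $k=2$, and let $\nu$ be a contact vector bundle on $M$. Every germ, along a closed set $A$, of a contact Haefliger structure along $\Ff$ with normal bundle $\nu$ extends to such a structure on $M$.
\end{proposition}

\begin{proof}
We proceed through a locally finite cover by cubes in foliated charts. So it is enough to find a structure near one cube $B_0\times[0,1]$ which agrees with the given one near the part of $A$ in the cube. Here $B_0$ is a cube in $\R^c\times\R^{q+1}$, which we embed in the torus $X=(S^1)^c\times(S^1)^{q+1}$. Trivialize $\nu$ near the cube. All the Haefliger structures and concordances below have trivialized normal bundles, and we use Remark \ref{rem:HEP} freely.

Subdivide $[0,1]$ finely by points $\lambda_i$. Choose compact sets $A_i\subset B_0$ such that $A_i\times[\lambda_i,\lambda_{i+1}]$ lies in the domain of the given structure and contains the part of $A$ in $B_0\times[\lambda_i,\lambda_{i+1}]$. We extend the germ along the union of these sets, first to the slices $X\times\{\lambda_i\}$, then to the slabs between them.

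\emph{Slices.} Near $(A_{i-1}\cup A_i)\times\{\lambda_i\}$, the structure is concordant to the pull-back of its restriction to the slice. Equip this restriction with a constant epimorphism onto the trivial bundle. By Theorem \ref{theor:main}, with $k=1$, it is concordant to an even-contact structure whose differential is homotopic to the constant one. By Theorem \ref{theor:McD}, the germ of the latter extends to $X$, with the trivialization.

\emph{Slabs.} We must now extend to $X\times[0,1]$ a germ along
\[
\Sigma=(X\times\{0,1\})\cup(A'\times[0,1]),
\]
with $A'$ compact. Contracting the last coordinate, we see that the germ along $(X\times\{0\})\cup(A'\times[0,1])$ is concordant to one pulled back from $X$. By Theorem \ref{theor:main}, we may thus assume that it is the pull-back of an even-contact structure $C^0$. We may also assume that the germ along $X\times\{1\}$ is the pull-back of a Haefliger structure $\Hh^1$, equal to $C^0$ near $A'$. Since the normal bundles are trivialized, $(\Hh^1,dC^0)$ is a formal structure, holonomic near $A'$. By Theorem \ref{theor:main} again, we may replace $\Hh^1$ by an even-contact structure $C^1$, with $dC^1$ homotopic to $dC^0$ relative to $A'$. Apply Proposition \ref{prop:conc} to this homotopy on $X\smallsetminus A'$. We get a precontact structure on $X\times[0,1]$ with the given germ along $\Sigma$. It is homotopic to the suspension relative to $\Sigma$, so the trivialization of the normal bundle extends.
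\end{proof}

\begin{theorem}\label{theor:two}
Let $q\geq3$ be odd, and let $\Ff$ have leaves of dimension $q+2$. Every almost precontact structure along $\Ff$ which is genuine near a closed set $A$ is homotopic, relative to $A$, to a genuine one. In particular, on any manifold $N$ of dimension $q+2$, the inclusion of precontact structures of class $q$ into almost precontact structures is a bijection on path components and on all homotopy groups.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:two}, the almost structure underlies a formal structure which is holonomic near $A$. Apply Theorem \ref{theor:main}. For the last statement, take the fibers of $\R^j\times N\to\R^j$, with $A=\{|t|\geq1\}$, for all $j\geq0$.
\end{proof}

\begin{example}
On the unit sphere $S^{4j+3}$ in quaternionic space, the hyperplanes $(\mathbf ip)^\perp$ split as the span of $\mathbf jp,\mathbf kp$ plus a complex bundle. So, for $j\geq1$, the sphere $S^{4j+3}$ has a precontact structure of class $4j+1$.
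\end{example}

\begin{remark}\label{rem:Dirac}
Theorem \ref{theor:main} has no analogue for presymplectic forms of constant rank. On $\mathbb T^4=\mathbb T^2\times\mathbb T^2$, the second projection defines a transversely symplectic Haefliger structure with trivial normal bundle. Let $K$ be the pull-back of $TS^2$ along a degree one map from the first factor. As $K\oplus\R^2$ is trivial, there is an epimorphism onto the normal bundle with oriented kernel $K$. A closed rank two form $\omega$ in the same concordance class would satisfy $\int e(\ker\omega)\wedge\omega>0$. By Connes' Gauss--Bonnet theorem for measured foliations \cite{C}, $\ker\omega$ would have a spherical leaf. The Euler class would be non-zero on this leaf, which is impossible in a torus.
\end{remark}

\section{Ordinary foliations}\label{sec:fol}

Now let $q\geq2$ be any integer. In the definitions of Sections \ref{sec:reminder} and \ref{sec:Haef}, replace contactomorphisms by diffeomorphisms, and contact vector bundles by vector bundles of rank $q$. Almost structures become subbundles of $T\Ff$ of codimension $q$, and genuine structures become subfoliations of $\Ff$.

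\begin{theorem}\label{theor:fol}
With these definitions, Theorems \ref{theor:main} and \ref{theor:two} and Corollary \ref{cor:path} hold for every $q\geq2$. In particular:
\begin{enumerate}
\item two foliations of positive dimension and codimension at least two which are concordant as formal structures are joined by a path of foliations;
\item on every manifold of dimension at least four, the inclusion of $2$-dimensional foliations into $2$-plane fields is a bijection on path components and on all homotopy groups.
\end{enumerate}
\end{theorem}

\begin{proof}
We list the changes. Section \ref{sec:Haef} needs none. Theorem \ref{theor:McD} is trivial, because line fields are integrable.

In Section \ref{sec:fill}, $H$ is a time dependent vector field and $C_H$ is spanned by $\partial_s+H$. For $V$ take the boundary $S^1\times S^{q-1}$ of a round tube about a round circle in $\R^{q+1}$, and let $G=\operatorname{Diff}(V)$. In Lemma \ref{lem:Reeb}, the form $\gamma$ of \eqref{eq:gamma} is nowhere zero on $S^1\times D$. It is integrable, being locally pulled back from a line or a plane. Use the leaves of $\ker\gamma$ times the points of $S^{q-1}$. Lemma \ref{lem:plug} only requires the Gauss map $V\to S^q$ to be null-homotopic, which holds as before because $q\geq2$. Propositions \ref{prop:fillV} and \ref{prop:fill} then have the same proofs, since Proposition \ref{prop:comm} covers diffeomorphism groups.

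In Proposition \ref{prop:conc}, write the line fields close to a given one as graphs, and form the broken line in this linear space. Boxes are flow boxes, and Gray's argument is not needed. In Proposition \ref{prop:elim}, the line field $\fa_1$ is already genuine. So we omit Step 1 and put $\fa_\lambda=\fa_1$ for $\lambda\geq1$. The proofs in Section \ref{sec:main} are unchanged.
\end{proof}

\appendix

\section{Smooth products of commutators}\label{app}

Rybicki \cite{R} proved that the identity component of the group of compactly supported contactomorphisms is perfect. We need the commutators to depend smoothly on their product, and to involve a prescribed element. Smooth perfectness is known for diffeomorphisms \cite{HRT} and for Hamiltonian diffeomorphisms \cite{Ed}, by arguments which start from rotations of a torus. Here we solve the linearized equation by local expansion, with an estimate of the Lasota--Yorke type familiar from transfer operators.

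\begin{proposition}\label{prop:comm}
Let $V$ be a closed manifold of positive dimension. Let $G$ be either the group of coorientation preserving contactomorphisms of a contact structure $\ker\alpha$ on $V$, or $\operatorname{Diff}(V)$. Let $R\in G$ have no fixed points. Then there are conjugates $R_0,\dots,R_m$ of $R$, and smooth maps $f_0,\dots,f_m$ from a neighborhood of $\id\in G$ to $G$, such that $f_j(\id)=\id$ and
\[
g=[f_0(g),R_0]\cdots[f_m(g),R_m],\qquad\text{where }[f,R]=fRf^{-1}R^{-1}.
\]
\end{proposition}

\begin{proof}
We write the proof in the contact case. The group $G$ is a tame Fr\'echet Lie group in the sense of Hamilton \cite{Ha}. Indeed, the chart which sends a contactomorphism to the generating function of its Legendrian graph \cite{L}, and its inverse, are built from differential operators, composition and inversion. The Lie algebra is $C^\infty(V)$, and
\[
\Ad_gH=(\kappa_gH)\circ g^{-1},\qquad\text{where }g^*\alpha=\kappa_g\alpha .
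\]
We use the Nash--Moser theorem in the following form \cite[III.1.1.3]{Ha}. If the derivative of a smooth tame map has a smooth tame family of right inverses near a point, then the map has a smooth local right inverse through that point.

\emph{Step 1: the linearized equation.} Put $R_0=R$ and $R_j=\psi_jR\psi_j^{-1}$, with $\psi_1,\dots,\psi_m$ to be chosen. Let $\Phi(f_0,\dots,f_m)=\prod[f_j,R_j]$, and let $p_j$ be the product of the factors preceding the one with index $j$. In right trivializations,
\[
d\Phi(H_0,\dots,H_m)=\sum_j(1-\Ad_{r_j})\Ad_{p_j}H_j,\qquad r_j=p_jf_jR_jf_j^{-1}p_j^{-1}.
\]
Put $g_j=r_jr_0^{-1}$ for $j\geq1$. Then
\[
1-\Ad_{g_j}=\bigl((1-\Ad_{r_j})-(1-\Ad_{r_0})\bigr)\Ad_{r_0}^{-1}.
\]
When all the $f_j$ are the identity, $g_j$ is $g_j^0:=[\psi_j,R]$. So it is enough to find a smooth tame family of right inverses of
\[
L_g(H_1,\dots,H_m)=\sum_{j\geq1}(1-\Ad_{g_j})H_j
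\]
for $g=(g_1,\dots,g_m)$ near $g^0$.

\emph{Step 2: expansion.} Call a connected Darboux chart $U$ \emph{small} if $R(U)\cap U=\emptyset$. If $\psi$ is compactly supported in a small chart $U$, then $[\psi,R]=\psi$ on $U$. Fix a Riemannian metric. Cutting off contact dilations, we find $\psi_1,\dots,\psi_l$, each supported in a small chart, and a partition of unity $\chi_1,\dots,\chi_l$, such that $\|(dg_j^0)^{-1}\|<\frac12$ on $\supp\chi_j$. Put
\[
T_gH=\sum_{j\leq l}\Ad_{g_j}(\chi_jH).
\]
Let $\|H\|_i$ be the largest supremum of the operator norms of $H,\nabla H,\dots,\nabla^iH$, and let $\|g\|_i$ be the $C^i$-norm of $g$ in fixed charts. In $\nabla^iT_gH$, the terms containing $\nabla^iH$ also contain $i$ factors $(dg_j)^{-1}$. Hence the Leibniz rule and the interpolation inequalities give, for $g$ in a $C^2$-neighborhood of $g^0$,
\[
\|T_gH\|_i\leq c\,2^{-i}\|H\|_i+c_i\bigl(\|H\|_{i-1}+\|g\|_{i+1}\|H\|_0\bigr),
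\]
with $c$ independent of $i$. Interpolating once more, we find $i_0\geq1$ such that, with new constants,
\begin{equation}\label{eq:LY}
\|T_gH\|_i\leq\tfrac12\|H\|_i+c_i(1+\|g\|_{i+1})\|H\|_0,\qquad i\geq i_0 .
\end{equation}
The inclusion $C^i\subset C^0$ is compact. So \eqref{eq:LY} shows that $1-\tau T_g$ has finite dimensional kernel and closed range on $C^i(V)$, for all $\tau\in[0,1]$. By homotopy invariance of the index, $1-T_g$ is Fredholm of index zero.

\emph{Step 3: the cokernel.} Consider the functions $(1-\Ad_{[\psi,R]})F=(1-\Ad_\psi)F$, where $\psi$ and the smooth function $F$ are compactly supported in the same small chart. We claim that their span is dense in $C^{i_0}(V)$. A continuous functional annihilating them is a distribution. It annihilates $X(F)-\kappa F$, for every vector field $X$ on the chart with $\mathcal L_X\alpha=\kappa\alpha$. Write $\alpha=dz-\sum y_j\,dx_j$. Taking for $X$ the fields $\partial_z$, $\partial_{x_j}$ and $\partial_{y_j}+x_j\partial_z$, we see that the distribution is a constant multiple of Lebesgue measure. For $X=z\partial_z+\sum y_j\partial_{y_j}$ we have $\int(X(F)-F)=-(n+2)\int F$, so the constant is zero. The claim follows.

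Thus we can choose $\psi_j$ and $F_j$, for $l<j\leq m$, so that the $(1-\Ad_{g_j^0})F_j$ form a basis of the cokernel of $1-T_{g^0}$ on $C^{i_0}(V)$. Choose functionals $\ell_j$, continuous on $C^0(V)$, which restrict to a basis of the dual of its kernel. Put
\[
S_gH=(1-T_g)H+\sum_{j>l}\ell_j(H)(1-\Ad_{g_j})F_j .
\]
Then $S_g=L_g\circ J$, where $JH=(\chi_1H,\dots,\chi_lH,\ell_{l+1}(H)F_{l+1},\dots,\ell_m(H)F_m)$. By construction, $S_{g^0}$ is injective on $C^{i_0}(V)$.

\emph{Step 4: tame inverses.} From \eqref{eq:LY} we get
\begin{equation}\label{eq:apriori}
\|H\|_i\leq2\|S_gH\|_i+c_i(1+\|g\|_{i+1})\|H\|_0,\qquad i\geq i_0 .
\end{equation}
Moreover, there is a constant $c$ with $\|H\|_0\leq c\|S_gH\|_{i_0+1}$ for all $H\in C^{i_0+1}(V)$ and all $g$ near $g^0$. Otherwise, there would be sequences $g^\nu\to g^0$ and $H_\nu$ with $\|H_\nu\|_0=1$ and $\|S_{g^\nu}H_\nu\|_{i_0+1}\to0$. By \eqref{eq:apriori}, the $H_\nu$ would be bounded in $C^{i_0+1}$. A subsequence would converge in $C^{i_0}$ to a non-zero element of $\ker S_{g^0}$, a contradiction.

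So, for $g$ in one neighborhood of $g^0$ and all $i>i_0$, the operator $S_g$ is injective of index zero on $C^i(V)$. It is therefore invertible on these spaces and on $C^\infty(V)$, and
\[
\|S_g^{-1}F\|_i\leq2\|F\|_i+c_i(1+\|g\|_{i+1})\|F\|_{i_0+1}.
\]
This estimate and the identity $S_g^{-1}-S_{g'}^{-1}=S_g^{-1}(S_{g'}-S_g)S_{g'}^{-1}$ show that the family of inverses is tame and continuous. Hence it is smooth tame \cite[II.3.1.1]{Ha}, and $J\circ S_g^{-1}$ is the required right inverse of $L_g$.

For $G=\operatorname{Diff}(V)$, take $H$ and $F$ to be vector fields, with $\Ad_gH=(dg\cdot H)\circ g^{-1}$, and use arbitrary coordinate charts. The estimates are the same. In Step 3 the distribution annihilates all brackets $[X,F]$. The constant fields $X$ show that it has constant coefficients, and the Euler field shows that they vanish.
\end{proof}

\end{document}
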